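# The Dry Ten Martini Problem: complete solution for the extended Harper model, and stability at critical coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which spectral gaps of the extended Harper model are open, for every irrational frequency and all couplings, real or complex. A gap is closed if and only if an explicit resonance occurs. Consequently the spectrum is a Cantor set whenever at least two hoppings are nonzero, while the triangular lattice and graphene each lose one of the four parity classes of gaps. We also prove that all gaps of the critical almost Mathieu operator stay open under small analytic perturbations, uniformly in the irrational frequency.

## 1. Introduction

Throughout, $\alpha\in\mathbb R\setminus\mathbb Q$ and $z=e^{2\pi i\theta}$. For $t\in\mathbb C^4\setminus\{0\}$ put
$$c(\theta)=t_1+t_3z+t_4z^{-1},\qquad v(\theta)=t_2z+\bar t_2z^{-1},$$
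$$(H_{t,\theta}\psi)_n=c\big(\theta+(n+\tfrac12)\alpha\big)\psi_{n+1}+\overline{c\big(\theta+(n-\tfrac12)\alpha\big)}\,\psi_{n-1}+v(\theta+n\alpha)\psi_n .$$
This describes an electron on $\mathbb Z^2$ with magnetic flux $\alpha$ and nearest and next-nearest neighbour hopping. The extended Harper model (EHM) is $t=(\lambda_2,1,\lambda_3,\lambda_1)$ with $\lambda_j\ge0$. Its regions I, II and III are those where $1$, $\lambda_2$ and $\lambda_1+\lambda_3$, respectively, is the largest of these three numbers. The almost Mathieu operator (AMO) is the case $\lambda_1=\lambda_3=0$.

Let $\Sigma$ be the spectrum and $N$ the integrated density of states. On each bounded gap, $N$ equals a *label* $\nu=k\alpha+l\in(0,1)$ with $k,l\in\mathbb Z$. A label is *open* if it is attained on a gap, and *closed* otherwise. The Ten Martini Problem asks whether $\Sigma$ is a Cantor set. The dry version asks whether all labels are open.

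### Previous results

* **AMO.** Avila and Jitomirskaya [AJ] proved Cantor spectrum. The dry problem was solved at noncritical coupling by Avila, You and Zhou [AYZ], and at critical coupling by Borgnia and Faust [BF]. Work of Avila, You and Zhou on the critical case is also reported in [GJY2]. A unitary analogue, in which some gaps collapse, is treated in [BFL].
* **EHM.** Han [Han] treated the dry problem in the open regions I and II for Diophantine $\alpha$. On the boundaries between the regions, and in region III with $\lambda_1=\lambda_3$, the spectrum has measure zero and so is a Cantor set [AJM, BJK]. Han left open the self-dual regime and Liouville frequencies. To our knowledge, even Cantor spectrum was unknown in region III with $\lambda_1\ne\lambda_3$, and in regions I and II for general Liouville $\alpha$.
* **Perturbations of the AMO.** Cantor spectrum is stable [GJY1]. The dry statement is known at supercritical energies [LXZ] and at subcritical energies (Ge, and also Li; see [Ge]). These results exclude critical energies.

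### Results

Aubry duality $t\mapsto\hat t=(\bar t_2,t_1,t_4,\bar t_3)$ preserves $\Sigma$ and $N$. Let $\mathfrak m(t)=\exp\int_0^1\log|c|\,d\theta$. Replacing $t$ by $\hat t$ if necessary, we may assume $\mathfrak m(t)\ge\mathfrak m(\hat t)$. Reflecting roots of $c$ in the unit circle, write
$$|c(\theta)|=\mathfrak m(t)\,|1+a_1z|\,|1+a_2z|,\quad |a_1|,|a_2|\le1,\qquad b=t_2/\mathfrak m(t).\tag{1}$$

**Theorem A.** *For every irrational $\alpha$ and every such $t$, the label $k\alpha+l$ is closed if and only if*
$$b=(-1)^l\big(a_1e^{i\pi n\alpha}+a_2e^{-i\pi n\alpha}\big)\quad\text{for some } n\in I_k:=\{1-|k|,\,3-|k|,\dots,|k|-1\}.\tag{2}$$

**Corollary 1.** *For every irrational $\alpha$, $\Sigma$ is a Cantor set whenever at least two of the $t_j$ are nonzero.*

**Corollary 2.** *For the EHM, the label $k\alpha+l$ is closed if and only if some $n\in I_k$ satisfies:*

1. *$\lambda_3e^{i\pi n\alpha}+\lambda_1e^{-i\pi n\alpha}=(-1)^l\min(1,\lambda_2)$, in the case $\lambda_1+\lambda_3\le\max(1,\lambda_2)$;*
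2. *$1+\lambda_2^2-2(-1)^l\lambda_2\cos\pi n\alpha=4\lambda_1\lambda_3\sin^2\pi n\alpha$, in the case $\lambda_1+\lambda_3\ge\max(1,\lambda_2)$.*

In particular, all gaps are open when $\lambda_1+\lambda_3<\min(1,\lambda_2)$. This includes the AMO at every coupling.

Corollary 2 also corrects [Han, Theorem 1.1], which asserts that all gaps are open throughout regions I and II. At $\lambda=(\frac12,2,\frac12)$, for example, every label with $k$ odd and $l$ even is closed. At the exceptional couplings the dual hopping has a zero, so dual eigenvalues need not be simple, and the step of [Han] that excludes reducibility to $\pm I$ fails.

**Corollary 3.** *Let $\alpha$ be irrational.*

1. *For the triangular lattice, $t=(1,1,1,0)$, the label $k\alpha+l$ is closed exactly when $k$ is odd and $l$ is even.*
2. *For tight-binding graphene with flux $\alpha$ per hexagon, the gaps at $1\pm(k\alpha+l)$ states per cell, where $0<k\alpha+l<1$, are closed exactly when $k$ and $l$ are both even.*

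Cantor spectrum for graphene was proved in [BHJ].

**Theorem B.** *There is an absolute constant $\varepsilon_0>0$ with the following property. Let $u$ be $1$-periodic, real on $\mathbb R$, and holomorphic with $|u|<\varepsilon_0$ on $|\operatorname{Im}\theta|<1$. Then for every irrational $\alpha$, all labels are open for*
$$\psi_{n+1}+\psi_{n-1}+\big(2\cos2\pi(\theta+n\alpha)+u(\theta+n\alpha)\big)\psi_n .$$

We prove Theorem B at critical and supercritical energies, and quote [Ge] for subcritical ones.

### Method

We follow the maximum of the Lyapunov exponent over a gap as a coupling varies. This strategy is that of [BF], with a precursor in Riedel [R]. The monotonicity proof in [BF] uses an identity special to nearest-neighbour hopping. Our replacement is a Hardy space inequality: the holomorphic completion of the Green function satisfies the same equations as the Green function, up to a source of one sign. This property survives both next-nearest hopping and analytic perturbation.

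The closed gaps are forced by a winding number, as in Thouless's charge pump. Reflection of a root of $c$ is also used in [BJK]. The product (7) below has an analogue for the Whittaker–Hill equation [DM].

## 2. Background

Let $(W_m\psi)_n=e^{2\pi im_2(\theta+n\alpha+m_1\alpha/2)}\psi_{n+m_1}$, so that $W_mW_{m'}=e^{i\pi\alpha(m_1m_2'-m_2m_1')}W_{m+m'}$. Then
$$H_t=t_1W_{(1,0)}+t_2W_{(0,1)}+t_3W_{(1,1)}+t_4W_{(1,-1)}+\text{adjoint}.$$
Duality is the automorphism $W_m\mapsto W_{(-m_2,m_1)}$ of the rotation algebra. It preserves the trace $\tau(A)=\int A_\theta(0,0)\,d\theta$.

A diagonal unitary replaces $c$ by $\gamma=\sqrt p$, where $p=|c|^2$. Call the resulting real Jacobi family $J(p,v)$. We write $\varphi_\pm=\varphi(\cdot\pm\alpha/2)$ and $\varphi_{\pm\pm}=\varphi(\cdot\pm\alpha)$. Put
$$D=\begin{pmatrix}E-v&-1\\ p_+&0\end{pmatrix}.$$
If $p>0$, the transfer cocycle is $D/\gamma_+\in SL(2,\mathbb R)$. We use the following known facts; see [MJ] for the first two.

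**(F1)** $\Sigma$ is independent of $\theta$ and is the support of the continuous measure $dN$. The set $\Sigma$, and $dN$ in the weak topology, depend continuously on $(\gamma,v)$. On the open set of $(\gamma,v,E)$ with $E\notin\Sigma$, the value $N(E)$ is locally constant. On this set $\tau\log|E-J|$ is smooth, with differential $\tau(G\,d(E-J))$, where $G=(E-J)^{-1}$.

**(F2)** Let $p>0$. Then $E\notin\Sigma$ if and only if the transfer cocycle is uniformly hyperbolic. Uniform hyperbolicity is equivalent, also for complex potentials, to the absence of nonzero bounded solutions for all $\theta$. The Lyapunov exponent of $D$ is $\tau\log|E-J|$ (Thouless formula).

**(F3)** [A] For an analytic $SL(2,\mathbb C)$ cocycle, the Lyapunov exponent on the circle $|z|=e^{-\epsilon}$ is convex and piecewise affine in $\epsilon$, with integer slopes. Where it is positive, it is locally affine if and only if the cocycle is uniformly hyperbolic on that circle. For real cocycles it is even in $\epsilon$.

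**(F4)** [AJS] For irrational $\alpha$, the Lyapunov exponent is continuous on analytic matrix cocycles, invertible or not.

Call $(a_1,a_2,b)$ *admissible* if $a_1$, $a_2$ and both roots of $X^2-bX+a_1a_2$ lie in the closed unit disc.

The triple in (1) is admissible. Indeed, the $z^2$ coefficient of $|c|^2$ is $t_3\bar t_4=\mathfrak m(t)^2a_1a_2$. If $X_1,X_2$ are the roots of $X^2-t_2X+t_3\bar t_4$, then
$$t_3(t_3z^2+t_2z+\bar t_4)=(t_3z+X_1)(t_3z+X_2).$$
Jensen's formula gives $|X_j|\le\mathfrak m(\hat t)\le\mathfrak m(t)$. This bound is immediate if $t_3=0$.

It therefore suffices to study, for admissible triples, the operator $J_1$ in the family
$$J_s=J\big(|1+sa_1z|^2|1+sa_2z|^2,\ s(bz+\bar bz^{-1})\big),\qquad 0\le s\le1 .$$
Write $\Sigma_s$ and $N_s$ for its spectrum and integrated density of states.

## 3. A Hardy space inequality

Consider the equation $\gamma_{n+1/2}\psi_{n+1}+\gamma_{n-1/2}\psi_{n-1}=V_n\psi_n$, where $\gamma=\sqrt p>0$ and $V$ are bounded, and $V$ may be complex. Assume that it has solutions $\psi^\pm$ decaying exponentially at $\pm\infty$, with $\gamma_{1/2}(\psi^-_1\psi^+_0-\psi^-_0\psi^+_1)=1$. The Green function is $G(m,n)=G(n,m)=\psi^-_m\psi^+_n$ for $m\le n$.

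We say that a pair of sequences $M=(g_n,f_{n+1/2})$ *has source* $\sigma$ if
$$f_{n+1/2}+f_{n-1/2}=2V_ng_n,\tag{3}$$
$$V_n(f_{n+1/2}-f_{n-1/2})-2(p_{n+1/2}\,g_{n+1}-p_{n-1/2}\,g_{n-1})=\sigma_n.\tag{4}$$
For two solutions $\psi,\psi'$, the pair
$$\psi\cdot\psi'=\big(\psi_n\psi'_n,\ \gamma_{n+1/2}(\psi_n\psi'_{n+1}+\psi_{n+1}\psi'_n)\big)$$
has source zero. This is immediate for $\psi=\psi'$ and follows in general by polarization. The *Green pair* is
$$X=\psi^+\cdot\psi^-=\big(G(n,n),\ 1+2\gamma_{n+1/2}G(n,n+1)\big).$$
Define a symmetric bilinear form at each bond by
$$B(M,M')_{n+1/2}=f_{n+1/2}f'_{n+1/2}-2p_{n+1/2}(g_ng'_{n+1}+g_{n+1}g'_n).$$

**Lemma 1.** *We have $B(X,X)=1$. Let $M=(g,f)$ be a bounded pair with source $\sigma$, and let $y=B(M,X)$. Then:*

(a) $y_{1/2}-y_{-1/2}=\sigma_0\,G(0,0)$;

(b) $B(M,M)_{1/2}=y_{1/2}^2+\sum_{m\le0<n}\sigma_m\sigma_nG(m,n)^2$;

(c) $g_0=\frac12(y_{1/2}+y_{-1/2})G(0,0)+\frac12\sum_n\operatorname{sgn}(n)\,\sigma_nG(0,n)^2$.

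*Proof.* By (3) and (4), $B(M,M)_{n+1/2}-B(M,M)_{n-1/2}=2\sigma_ng_n$. Polarization gives
$$B(M,M')_{n+1/2}-B(M,M')_{n-1/2}=\sigma_ng'_n+\sigma'_ng_n,\tag{5}$$
which proves (a).

Let $P^\pm=\psi^\pm\cdot\psi^\pm$. The Wronskian normalization gives $B(X,X)=1$, $B(P^+,P^-)=-2$ and $B(X,P^\pm)=B(P^\pm,P^\pm)=0$. Thus $X,P^+,P^-$ form a basis for the data $(g_0,f_{1/2},g_1)$.

Summing (5) over half-lines gives
$$B(M,P^+)_{1/2}=-\sum_{n\ge1}\sigma_n(\psi^+_n)^2,\qquad B(M,P^-)_{1/2}=\sum_{n\le0}\sigma_n(\psi^-_n)^2 .$$
Hence, at this bond,
$$M=y_{1/2}X-\tfrac12\Big(\sum_{n\le0}\sigma_n(\psi_n^-)^2\Big)P^++\tfrac12\Big(\sum_{n\ge1}\sigma_n(\psi_n^+)^2\Big)P^- .$$
This gives (b). Together with (a), it gives (c). ∎

For quasiperiodic coefficients we regard pairs as functions of $\theta$, through $g_n=g(\theta+n\alpha)$ and $f_{n+1/2}=f(\theta+(n+\frac12)\alpha)$. For real analytic $g$, put
$$\mathcal Cg=\hat g(0)+2\sum_{n>0}\hat g(n)z^n .$$
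This is holomorphic on the closed unit disc, and its real part on the circle is $g$.

**Proposition 2.** *Let $p\ge0$ be a trigonometric polynomial of degree at most two, whose $z^2$ coefficient is $X_1X_2$. Let $v=2\operatorname{Re}\big((X_1+X_2)z\big)$. Suppose that the real energy $E$ is outside the spectrum of $J(p,v)$, and that $g(\theta)=G_\theta(0,0)$ has mean zero. Then*
$$\xi:=2(X_1-X_2)\int_0^1 g(\theta)\,z\,d\theta\qquad\text{satisfies}\qquad|\operatorname{Re}\xi|\le1 .$$

*Proof.* Since $\partial_E\int g=-\tau(G^2)<0$, the zero $E$ of $\int g$ persists when a small positive constant is added to $p$. By taking a limit, we may assume $p>0$. Then the Green pair $X=(g,f)$ for $V=E-v$ is real analytic.

Let $\mathbf g=\mathcal Cg=2\hat g(1)z+\cdots$. The function $(\mathcal Cf)_++(\mathcal Cf)_--2V\mathbf g$ is holomorphic in the disc. By (3) it is imaginary on the circle, so it is an imaginary constant. Adding an imaginary constant to $\mathcal Cf$, we obtain $\mathbf f$ with
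$$\mathbf f_++\mathbf f_-=2V\mathbf g,\qquad\text{and hence}\qquad \mathbf f(0)=-2\,\overline{(X_1+X_2)}\,\hat g(1).$$

The source of $M=(\mathbf g,\mathbf f)$ is
$$\sigma=V(\mathbf f_+-\mathbf f_-)-2(p_+\mathbf g_{++}-p_-\mathbf g_{--}).$$
The first term is holomorphic at $0$. So is the second, because $p_+\mathbf g_{++}$ and $p_-\mathbf g_{--}$ have the same polar part $2\overline{X_1X_2}\,\hat g(1)/z$. On the circle $\operatorname{Re}\sigma=0$. Therefore $\sigma=i\kappa$ for a real constant $\kappa$.

The function $Q=B(M,M)=\mathbf f^2-4p\,\mathbf g_+\mathbf g_-$ is holomorphic in the disc, and $Q(0)=\bar\xi^{\,2}$. On the circle $B(M,X)=1+iR$ with $R$ real, so Lemma 1(b) gives
$$Q=(1+iR)^2-\kappa^2\sum_{m\le0<n}G(m,n)^2 .$$
Thus the boundary values of $Q$ lie in the closed convex set
$$\{Q:\operatorname{Re}Q\le1-\tfrac14(\operatorname{Im}Q)^2\}=\{x^2:|\operatorname{Re}x|\le1\}.$$
Their mean $Q(0)$ lies in this set too. ∎

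## 4. Open gaps persist

Fix an admissible triple. Let $L_s(E)$ be the Lyapunov exponent of the cocycle $D$ associated with $J_s$.

**Lemma 3.** *$L_s=0$ on $\Sigma_s$ for $0<s\le1$.*

*Proof.* This is Avila's argument for the AMO [A]. Let $s<1$. Then $\log\gamma$ is analytic near the unit circle and has mean zero. So $D$ and the transfer cocycle have the same exponent on nearby circles. In particular, $L_s\ge0$.

After conjugation by $\operatorname{diag}(1,z)$, the cocycle $D$ becomes
$$z\left[\begin{pmatrix}-sb&-1\\ s^2a_1a_2&0\end{pmatrix}+O(1/z)\right]\qquad(z\to\infty).$$
By admissibility the constant matrix has spectral radius at most $1$. Hence the exponent of $D$ on $|z|=e^\epsilon$ is at most $\epsilon+o(1)$ as $\epsilon\to\infty$.

If $E\in\Sigma_s$ and $L_s(E)>0$, then (F2), (F3) and convexity bound this exponent below by $L_s(E)+\epsilon$. This is a contradiction. The case $s=1$ follows from (F1) and (F4). ∎

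**Proposition 4.** *If a label is open for $J_{s_0}$, where $0<s_0<1$, then it is open for $J_s$ for all $s\in[s_0,1]$.*

*Proof.* Suppose the label is open at some $s<1$. On its gap, $L_s(E)=\tau\log|E-J_s|$ has negative second derivative, and it vanishes at both endpoints. So it has a unique, nondegenerate maximum $h(s)>0$. The function $h$ is smooth, and $\tau(G)=0$ at the maximizer.

We may realize $J_s$ with the hopping $(1+sa_1z)(1+s\bar a_2z^{-1})$. This is $H_t$ for
$$t=(1+s^2a_1\bar a_2,\ sb,\ sa_1,\ s\bar a_2).$$
The rescaled dual $s^{-1}H_{\hat t}$ has hopping $\bar b+\bar a_2z+\bar a_1z^{-1}$, which is independent of $s$. Its potential is
$$2\operatorname{Re}\big((X_1+X_2)z\big),\qquad X_1=1/s,\quad X_2=sa_1\bar a_2 .$$
The squared modulus of its hopping has $z^2$ coefficient $a_1\bar a_2=X_1X_2$. Thus Proposition 2 applies to this operator at the maximizer.

Now $h(s)=\log s+\max_E\tau\log|E-s^{-1}H_{\hat t}|$, with the maximum taken over the rescaled gap. Also $s\partial_s(X_1+X_2)=-(X_1-X_2)$. Therefore
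$$sh'(s)=1+\operatorname{Re}\xi\ge0.\tag{6}$$

Suppose $s_*\in(s_0,1]$ is the first value at which the label is closed. Let $E_*$ be a limit point of the maximizers as $s\uparrow s_*$. By (6) and (F4), $L_{s_*}(E_*)\ge h(s_0)>0$. Lemma 3 gives $E_*\notin\Sigma_{s_*}$. By (F1), the gap containing $E_*$ carries the given label, a contradiction. ∎

## 5. Small coupling

Fix a label $\nu=k\alpha+l$. Put $K=|k|\ge1$ and $\zeta=-(-1)^le^{-i\pi K\alpha}\notin\mathbb R$. Define
$$d_j=-2(-1)^l\cos\pi\alpha(2j-K),\qquad e_j=b-(-1)^l\big(a_1e^{i\pi\alpha(2j+1-K)}+a_2e^{-i\pi\alpha(2j+1-K)}\big).$$
Since $\alpha$ is irrational, $d_j=d_0$ only for $j=0$ and $j=K$. Set
$$\Gamma=\frac{e_0e_1\cdots e_{K-1}}{\prod_{j=1}^{K-1}(d_0-d_j)},\qquad \mu=\frac{i\Gamma}{2\operatorname{Im}\zeta}.\tag{7}$$
Then $\mu$ is a polynomial of degree $K$ in $b$, and (2) says exactly that $\mu=0$.

**Proposition 5.** *Let $(a_1,a_2,b)$ range over a compact set on which $\mu\ne0$. There are $s_0>0$ and a real energy $E(s)$, continuous in all parameters, such that for $0<s\le s_0$:*

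(i) *$E(s)\notin\Sigma_s$ and $N_s(E(s))=\nu$;*

(ii) *if $\psi\neq0$ is a real solution of $J_s\psi=E(s)\psi$ at $\theta=0$ that decays at $+\infty$, then $(\zeta\psi_0-\psi_1)^2/\mu\notin[0,\infty)$.*

*Proof.* **Step 1: an approximate Bloch wave.** Use the hopping $c=(1+sa_1z)(1+s\bar a_2z^{-1})$. On sequences $\zeta^n\varphi(\theta+n\alpha)$ the operator acts by
$$\mathcal H\varphi=\zeta c_+\varphi_{++}+\bar\zeta\,\bar c_-\varphi_{--}+v\varphi .$$
This operator is self-adjoint on $L^2(\mathbb T)$. We have $\mathcal H=\mathcal H_0+s\mathcal H_1+s^2\mathcal H_2$, where $\mathcal H_0z^j=d_jz^j$, the operator $\mathcal H_2$ is diagonal in the basis $z^j$, and $\mathcal H_1z^j\in e_jz^{j+1}+\mathbb Cz^{j-1}$.

We solve
$$(\mathcal H-E(s))\varphi=s^K\Gamma z^K+O(s^{K+1})\tag{8}$$
order by order, with $\varphi=1+\sum_{j=1}^Ks^j\varphi_j$ and $E(s)=d_0+\sum_{j=1}^Ks^jE_j$. Here $\varphi_j$ has Fourier modes in $[-j,j]\setminus\{0,K\}$.

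At order $j$, mode $0$ determines $E_j$, and the modes other than $0$ and $K$ determine $\varphi_j$. For $j<K$ the top coefficient is
$$\hat\varphi_j(j)=e_{j-1}\hat\varphi_{j-1}(j-1)/(d_0-d_j),\qquad\text{where }\varphi_0=1.$$
Mode $K$ first appears at order $K$, with coefficient $\Gamma$. This proves (8). Pairing (8) with $\varphi$ gives $\operatorname{Im}E(s)=O(s^{K+1})$, so the polynomial $E(s)$ is real.

The Taylor coefficients in $s$ of $\arg c$ are trigonometric polynomials of mean zero. So there is a real trigonometric polynomial $\chi=O(s)$ with $\chi_+-\chi_-=\arg c+O(s^{K+1})$. For $\theta\in\mathbb R$ put
$$\Phi_n=e^{-i\pi K\theta}\zeta^n(e^{i\chi}\varphi)(\theta+n\alpha)=e^{-i\pi K\theta}\zeta^n+O(s).$$
Since $\zeta e^{2\pi iK\alpha}=\bar\zeta$, equation (8) gives
$$(J_s-E(s))\Phi=s^K\Gamma\,\bar\Phi+O(s^{K+1}),$$
uniformly in $n$ and $\theta$.

**Step 2: an increasing quadratic form.** For a real solution of $J_s\psi=E(s)\psi$, let
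$$Z_n=\gamma_{n+1/2}(\psi_n\Phi_{n+1}-\psi_{n+1}\Phi_n)=(\zeta\psi_n-\psi_{n+1})\Phi_n\,(1+O(s)).$$
Thus $|Z_n|\asymp|\psi_n|+|\psi_{n+1}|$, and $\psi_n=\operatorname{Im}(Z_n\bar\Phi_n)/\operatorname{Im}\zeta+O(s|Z_n|)$. It follows that
$$Z_n-Z_{n-1}=\psi_n\big((J_s-E(s))\Phi\big)_n=s^K\mu\,(\bar Z_n-\bar\Phi_n^2Z_n)+O(s^{K+1}|Z_n|).$$

Fix an integer $T\ge1+1/|\operatorname{Im}\zeta|$. Sums of consecutive powers of $\bar\zeta^2$ have modulus at most $T-1$. Hence
$$Z_{n+T}=Z_n+s^K\mu\,(T\bar Z_n-\Xi Z_n)+O(s^{K+1}|Z_n|),\qquad|\Xi|\le T-1 .$$
For small $s$, the quantity $F_n=\operatorname{Re}(\bar\mu Z_n^2)$ therefore satisfies
$$F_{n+T}-F_n\ge s^K|\mu|^2|Z_n|^2.\tag{9}$$

If $\psi$ is bounded, (9) gives $\sum_j|Z_{jT}|^2<\infty$. Then $F_{jT}\to0$ as $j\to\pm\infty$, and (9) forces $\psi=0$. By (F2), $E(s)\notin\Sigma_s$.

By (F1), $N_s(E(s))$ is constant for small $s>0$. As $s\to0$ it tends to $N_0(d_0)=N_0(-2\cos\pi\nu)=\nu$. This proves (i).

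If $\psi\neq0$ decays at $+\infty$, then (9) gives $F_0<0$. At $\theta=0$ we have $Z_0=(\zeta\psi_0-\psi_1)(1+O(s))$, and (ii) follows. ∎

## 6. Proof of Theorem A and its corollaries

**Nonresonant labels are open.** If $\mu\ne0$, Propositions 5 and 4 show that the label is open for every $s\in(0,1]$.

**Resonant labels are closed.** Suppose that $\mu=0$ at the admissible triple $(a_1,a_2,b)$, but that the label is open for $J_1$. Choose $s_1<1$ close to $1$. Then choose a closed disc $\mathbb D$ centred at $b$, so small that:

* for every $b'\in\mathbb D$, the triple $s_1(a_1,a_2,b')$ is admissible and the label is open there;
* $\mu(b')\ne0$ on $\partial\mathbb D$.

The condition $\mu\ne0$ is invariant under scaling of the triple. By the first part, the label is open at $s(a_1,a_2,b')$ for all $b'\in\partial\mathbb D$ and $0<s\le s_1$.

Take $s_0<s_1$ as in Proposition 5 for the compact set given by $b'\in\partial\mathbb D$. The label is open on the whole topological disc
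$$\mathcal D=(\mathbb D\times\{s_1\})\cup(\partial\mathbb D\times[s_0,s_1]).$$
Gaps are intervals, so a partition of unity gives a continuous choice of energy in the gap over $\mathcal D$. We can take it equal to $E(s_0)$ on $\partial\mathcal D=\partial\mathbb D\times\{s_0\}$.

The hopping does not vanish on $\mathcal D$. So the stable line $[\psi_0:\psi_1]$ at $\theta=0$ defines a continuous map $\mathcal D\to\mathbb{RP}^1$. Consequently
$$(\zeta\psi_0-\psi_1)^2/|\zeta\psi_0-\psi_1|^2$$
has winding number zero along $\partial\mathcal D$.

By Proposition 5(ii), this winding number equals that of $\mu$ along $\partial\mathbb D$. The latter is positive, because $\mu$ is a polynomial in $b'$ vanishing at $b$. This contradiction proves Theorem A. ∎

*Proof of Corollary 1.* If $(a_1,a_2,b)=0$, then $t_2=0$ and $c$ is a monomial, so only one $t_j$ is nonzero. Otherwise, $a_1x^2-bx+a_2$ has at most two roots. Condition (2) says that $x=(-1)^le^{i\pi n\alpha}$ is a root.

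This number determines $n$ and $l\bmod2$, and hence $(k,l)\bmod 2$. So at least two of the four parity classes consist of open labels. Each class is dense in $(0,1)$. By (F1), $\Sigma$ has neither interior points nor isolated points. ∎

*Proof of Corollary 2.* For the EHM, Jensen's formula gives
$$\mathfrak m(t)=\tfrac12\big(x+\sqrt{x^2-4\lambda_1\lambda_3}\big),\qquad x=\max(\lambda_2,\lambda_1+\lambda_3).$$
The same formula with $1$ in place of $\lambda_2$ gives $\mathfrak m(\hat t)$. Let $\mathfrak m$ be the larger of the two.

In case 1, $\{a_1,a_2\}=\{\lambda_1/\mathfrak m,\lambda_3/\mathfrak m\}$ and $b=\min(1,\lambda_2)/\mathfrak m$. Since $I_k=-I_k$, condition (2) is the stated one.

In case 2, $\mathfrak m=\max(\lambda_1,\lambda_3)$, $a_1+a_2=\lambda_2/\mathfrak m$, $a_1a_2=\lambda_1\lambda_3/\mathfrak m^2$ and $b=1/\mathfrak m$. Take the difference of the two sides of (2) for $n$ and for $-n$. The product of these differences is
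$$b^2-2(-1)^lb(a_1+a_2)\cos\pi n\alpha+(a_1+a_2)^2-4a_1a_2\sin^2\pi n\alpha,$$
and its vanishing is the stated condition. ∎

*Proof of Corollary 3.* For the triangular lattice, $(a_1,a_2,b)=(1,0,1)$. So (2) means that $n=0$ and $l$ is even.

The graphene Hamiltonian is $\begin{pmatrix}0&A\\A^*&0\end{pmatrix}$, with $A=1+W_{(1,0)}+W_{(0,1)}$. We have $A^*A=3+H_t$ for $t=(1,1,0,e^{i\pi\alpha})$. Thus the number of states per cell below $\pm E$, for $E>0$, is $1\pm N(E^2-3)$. Here $(a_1,a_2,b)=(e^{-i\pi\alpha},0,1)$, so (2) means that $n=1$ and $l$ is even. ∎

## 7. Proof of Theorem B

Now $p=1$. We include the energy in $V=E-v$ and consider $V-\Delta$, where $(\Delta\psi)_n=\psi_{n+1}+\psi_{n-1}$. Write $L(V)$ and $N(V)$ for the Lyapunov exponent and the integrated density of states.

The potential no longer extends meromorphically to $z=0$. We replace regularity at the origin by a boundary condition on a small circle.

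### 7.1. Setting

Let $r=1/100$. For a Laurent series $\varphi$, put $\|\varphi\|_\rho=\sum|\hat\varphi(n)|\rho^n$ and $[\varphi]=\hat\varphi(0)$. We use the following spaces:

* $\mathcal W$ is the Banach algebra with norm $\|\cdot\|_r$, with Fourier projections $P_{<0}$ and $P_{\le0}$.
* $\mathcal W^+=\ker P_{<0}$.
* $\mathcal R\subset\mathcal W$ is the real subalgebra defined by $\hat\varphi(-n)=\overline{\hat\varphi(n)}$. Its elements are holomorphic on $r<|z|<1/r$ and real on $|z|=1$.

The perturbation in Theorem B lies in $\mathcal R$, and $\|u\|_r\le C\varepsilon_0$.

A *base potential* is $E-\lambda(z+z^{-1})$ with $|E|\le20$ and $1\le\lambda\le2$. Below, $V\in\mathcal R$ is within a small distance $\varepsilon$ of a base potential. The letters $c,C$ now denote positive absolute constants. Shifts are isometries for every $\|\cdot\|_\rho$, so all Neumann series below, and their derivatives in $V$, are bounded uniformly in $\alpha$.

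For $r\le\rho\le2r$ we have $\|1/V\|_\rho\le1/20$. Hence
$$G^\circ=\sum_{j\ge0}(V^{-1}\Delta)^jV^{-1}$$
is an exponentially decaying Green function on $r\le|z|\le2r$. The continued fraction $m=V-1/m_{++}$ converges there and gives $\psi^+$ through $m_n=\psi^+_{n-1}/\psi^+_n$. The solution $\psi^-$ is obtained in the same way.

Thus Lemma 1 applies on this annulus. Denote the Green pair there by $X^\circ=(g^\circ,f^\circ)$. At a base potential, all entries of $G^\circ$ lie in $z\mathcal W^+$, and $g^\circ/z$ has a uniformly bounded inverse in $\mathcal W^+$.

Put $\Lambda(V)=[\log(-zm)]$ and $\ell(V)=\operatorname{Re}\Lambda(V)$. A variation $\eta$ of $V$ changes $\log m_0$ by $\sum_{n\ge0}\eta_n(\psi_n^+)^2/(\psi^+_0\psi^+_{-1})$. Average over the phase, shift each term, and use the telescoping sum $\sum_{j\le0}1/(\psi_j^+\psi_{j-1}^+)=\psi_0^-/\psi_0^+$. This gives
$$d\Lambda(\eta)=[g^\circ\eta],\qquad[g^\circ\,\partial_\theta V]=[\partial_\theta m/m]=-2\pi i.\tag{10}$$

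On the circles $|z|=e^{-\epsilon}\in[r,2r]$, the Lyapunov exponent is $\ell+\epsilon$. By (F3), the exponent for $0\le\epsilon<\log(1/r)$ is therefore
$$\max\big(L(V),\ \ell(V)+\epsilon\big).\tag{11}$$
Define the *height* $h(V)=L(V)-\ell(V)\ge0$. It is continuous by (F4).

Call $V$ *gapped* if $V-\Delta$ is invertible for real $\theta$. In that case, write $G$ for the inverse and $X=(g,f)$ for the Green pair on the unit circle. By (F1), (F2) and (10),
$$dh(\eta)=\int g\eta\,d\theta-\operatorname{Re}[g^\circ\eta].\tag{12}$$
Put $S(\theta)=\sum_{m\le0<n}G_\theta(m,n)^2$.

**Lemma 6.** *If $V$ is not gapped and $\ell(V)\ge0$, then $h(V)=0$. If $V$ is gapped, then*
$$h(V)\ge c/\|G\|,\qquad\int S\,d\theta\ge c\|G\| .$$

*Proof.* Suppose $V$ is not gapped. By (F3), either $L=0$ or (11) has a corner at $\epsilon=0$. If $\ell\ge0$, both alternatives give $h=0$.

Suppose $V$ is gapped, and note that $\|G\|\ge c$. The operator remains invertible on $|z|=e^{-\epsilon}$ for $|\epsilon|\le c/\|G\|$. So it has no nonzero bounded solutions there. By (F2) and (F3), the exponent is constant on this range, and (11) gives $h\ge c/\|G\|$.

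Muckenhoupt's weighted Hardy inequality [Mu] bounds the norm of the matrix $(\psi_m^-\psi_n^+\mathbf 1_{m<n})$ by
$$2\sup_j\Big(\sum_{m\le j}|\psi^-_m|^2\sum_{n>j}|\psi_n^+|^2\Big)^{1/2}\le2\max S^{1/2}.$$
Also $G(n,n)=V_{n+1}G(n,n+1)-G(n,n+2)$. Hence $\|G\|\le C\max S^{1/2}$.

The function $S^{1/2}$ is the norm of a rank-one block of $G_\theta$. It is therefore Lipschitz with constant $C\|G\|^2$. So $S\ge c\|G\|^2$ on an interval of length $c/\|G\|$. ∎

### 7.2. Holomorphic completion on an annulus

Consider the real-linear map
$$\Theta:\mathcal R\to P_{\le0}\mathcal W\times\mathbb R,\qquad\Theta\varphi=\big(P_{\le0}(g^\circ\varphi),\,[\varphi]\big).$$
At a base potential it is an isomorphism. Indeed, $g^\circ/z$ is invertible in $\mathcal W^+$, and an element of $\mathcal R$ is freely determined by its negative modes and its real mean. So $\Theta$ is an isomorphism for small $\varepsilon$. Define
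$$w=w(V)=\Theta^{-1}(0,1).$$
Then $g^\circ w\in z\mathcal W^+$. Moreover $w=1+O(\varepsilon)$ depends smoothly on $V$, and $w=1$ at base potentials.

**Lemma 7.** *Suppose $V$ is gapped and $\int gw\,d\theta=0$. Then there is a pair $M=(\mathbf g,\mathbf f)\in\mathcal W^2$, holomorphic on $r<|z|\le1$, such that:*

* *$\operatorname{Re}M=X$ on $|z|=1$;*
* *$M$ has source $i\kappa w$ for some $\kappa\in\mathbb R$;*
* *$y=B(M,X^\circ)$ lies in $\mathcal W^+$.*

*Proof.* For $\varphi\in\mathcal W$ put $\varphi^\flat=(\varphi_++\varphi_-)/(2V)$, so that $(\varphi^\flat,\varphi)$ satisfies (3). Put $\mathsf Y\varphi=B\big((\varphi^\flat,\varphi),X^\circ\big)$. Then $\|\mathsf Y-1\|<1/2$. At base potentials, $\mathsf Y$ preserves $\mathcal W^+$.

Define $\Psi:\mathcal R^2\times\mathbb R\to P_{<0}\mathcal W\times\mathcal R$ by
$$\Psi(Y_1,Y_2,\kappa')=\big(P_{<0}\mathsf YY_1,\ \ (Y_1)_++(Y_1)_--2VY_2-2\kappa'\sin2\pi\theta\big).$$
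At a base potential, the first component is onto and determines $Y_1$ up to a real constant. Also
$$\mathcal R=V\mathcal R\oplus\mathbb R\oplus\mathbb R\sin2\pi\theta .$$
This holds because $V$ has two zeros in the annulus, counted with multiplicity, and $1,\sin2\pi\theta,V$ are independent Laurent polynomials of degree at most one. So $\Psi$ is an isomorphism with uniformly bounded inverse. This remains true for small $\varepsilon$.

By (3), $(\mathcal Cf)_++(\mathcal Cf)_--2V\mathcal Cg\in i\mathcal R$. Using $\Psi^{-1}$, we obtain $\mathbf f=\mathcal Cf+iY_1$, $\mathbf g=\mathcal Cg+iY_2$ and $\kappa'\in\mathbb R$ with
$$y:=\mathsf Y\mathbf f\in\mathcal W^+,\qquad\mathbf f_++\mathbf f_--2V\mathbf g=\kappa'(z-z^{-1}).$$
Thus $\mathbf f^\flat=\mathbf g+\kappa'\chi$, where $\chi=(z-z^{-1})/(2V)$. At a base potential, $\chi\in\mathcal W^+$ and $[\chi]=1/(2\lambda)$.

The function $\sigma=V(\mathbf f_+-\mathbf f_-)-2(\mathbf g_{++}-\mathbf g_{--})$ lies in $i\mathcal R$. On $|z|=r$, the pair $(\mathbf f^\flat,\mathbf f)$ has source
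$$\sigma^\flat=\sigma-2\kappa'(\chi_{++}-\chi_{--}).$$
By Lemma 1(a), $g^\circ\sigma^\flat=y_+-y_-\in z\mathcal W^+$. This determines the first component of $\Theta(\sigma/i)$. Inverting $\Theta$ gives
$$\sigma^\flat=i\kappa w+\kappa'\vartheta,\qquad\kappa=[\sigma/i]\in\mathbb R.$$
Here $\vartheta$ is a smooth function of $V$ alone, and it lies in $\mathcal W^+$ at base potentials.

It remains to prove that $\kappa'=0$. Let
$$\mathcal N\varphi=\tfrac12\sum_n\operatorname{sgn}(n)\,G^\circ(0,n)^2\,\varphi(\cdot+n\alpha).$$
Lemma 1(c) gives
$$\mathbf g+\kappa'\chi=\tfrac12(y_++y_-)g^\circ+i\kappa\,\mathcal Nw+\kappa'\mathcal N\vartheta.\tag{13}$$
Multiply by $w$ and take means. The first term on the right contributes zero, since $y\in\mathcal W^+$ and $g^\circ w\in z\mathcal W^+$. Also $[w\,\mathcal Nw]=0$, since the terms $n$ and $-n$ cancel after a shift. Therefore
$$0=\int gw\,d\theta=\operatorname{Re}[\mathbf gw]=\kappa'\operatorname{Re}[w\,\mathcal N\vartheta-w\chi]=\kappa'\Big(-\frac1{2\lambda}+O(\varepsilon)\Big).$$
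So $\kappa'=0$. ∎

### 7.3. A differential inequality

**Lemma 8.** *There is an absolute $h_0>0$ such that the following holds for small $\varepsilon$. Suppose $V$ is gapped, $\int gw\,d\theta=0$ and $h(V)<h_0$. If $\eta\in\mathcal R$ and $\|\eta-2\cos2\pi\theta\|_r\le\varepsilon$, then*
$$dh(\eta)\ge-C\,h(V).$$

*Proof.* Take $M$, $\kappa$ and $y$ from Lemma 7. Put $Q=B(M,M)$ and $\delta=1-\operatorname{Re}[Q]$.

On the unit circle, $B(M,X)=1+iR$ with $R$ real. Since $w$ is close to $1$, Lemma 1(b) gives $\operatorname{Re}(1-Q_+)\ge\frac12\kappa^2S$. Lemma 6 and the positivity of $\operatorname{Re}(1-Q)$ imply
$$\delta\ge c\kappa^2\|G\|\ge c\kappa^2,\qquad\big|\hat Q(n)+\overline{\hat Q(-n)}\big|\le2\delta\quad(n\ne0).\tag{14}$$

On $r\le|z|\le2r$, Lemma 1(b) gives $Q=y^2+O(\kappa^2)$. The function $y$ has no negative modes, so it extends holomorphically to $|z|\le2r$. Hence $|\hat Q(-n)|\le C\kappa^2r^n$ for $n>0$. With (14), this gives $|Q-[Q]|\le C\delta$ on $|z|=2r$. Consequently
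$$\operatorname{Re}\big(y(0)^2\big)=1-\delta+O(\kappa^2),\qquad|y^2-y(0)^2|\le C_1\delta\quad\text{on }|z|\le2r.\tag{15}$$

Let $\omega=\max_{|z|\le2r}|y-y(0)|$. If $|y(0)|^2\le2C_1\delta$, then $\omega\le C\sqrt\delta$. Otherwise $y/y(0)$ is the principal square root of $y^2/y(0)^2$, and $\omega\le C_1\delta/|y(0)|$. When $\delta$ is small, (15) shows that the second case holds with $|y(0)|\ge\frac12$. In all cases,
$$\omega\le C\min(\delta,\sqrt\delta).\tag{16}$$

Let $\varphi$ be $\eta$ or $\partial_\theta V$. At a base potential, and with $\eta=2\cos2\pi\theta$, the product $g^\circ\varphi$ has no negative modes. Hence $\|P_{<0}(g^\circ\varphi)\|_{2r}\le C\varepsilon$ in general. Using (13) on $|z|=2r$, we obtain
$$\int g\varphi\,d\theta=\operatorname{Re}[\mathbf g\varphi]=\operatorname{Re}\big(y(0)[g^\circ\varphi]\big)+O(\varepsilon\omega+|\kappa|).\tag{17}$$

Write $y(0)=x+ix'$. Translation invariance of $L$ gives $\int g\,\partial_\theta V\,d\theta=0$. So (10) and (17) imply
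$$|x'|\le C(\varepsilon\omega+|\kappa|).$$
By (15) and (16),
$$\delta=1-x^2+x'^2+O(\kappa^2)\le2(1-x)+C\varepsilon^2\delta+C\kappa^2 .$$
Thus $1-x\ge\delta/4-C\kappa^2$.

Finally, $[g^\circ\eta]=-1/\lambda+O(\varepsilon)$ with $1\le\lambda\le2$. Equations (12), (17), (16) and (14) give
$$\begin{aligned}dh(\eta)&=(x-1)\operatorname{Re}[g^\circ\eta]+O(\varepsilon\omega+|\kappa|)\\&\ge\delta/12-C\varepsilon\delta-C\kappa^2-C|\kappa|\\&\ge(c\|G\|-C)\kappa^2-C|\kappa| .\end{aligned}$$
If $h_0$ is small, then $\|G\|$ is large by Lemma 6. Minimizing over $\kappa$ gives $dh(\eta)\ge-C/\|G\|\ge-Ch(V)$. ∎

### 7.4. Conclusion

Fix a label $\nu$. Choose $E_*\in\Sigma$ with $N(E_*)=\nu$, and put $V_*=E_*-2\cos2\pi\theta-u$. Note that $|E_*|\le5$.

**Case $\ell(V_*)<0$.** By (11) and (F3), $L(V_*)=0$. The complexified exponent vanishes near the unit circle, and its first nonzero slope is one. Such an energy is called subcritical of Type I. By [Ge, Theorem 1.1], for every irrational frequency and real analytic potential, a subcritical Type I energy at which $N$ equals a label is an endpoint of an open gap with that label.

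**Case $\ell(V_*)\ge0$.** This case contains all critical and supercritical energies. Put
$$V_s=E_*-2(2-s)\cos2\pi\theta-su,\qquad0\le s\le1 .$$
Let $V_{s,t}$, for $|t|\le12$, solve the differential equation $\partial_tV=w(V)$ in $\mathcal R$ with $V_{s,0}=V_s$.

For $u=0$ the solution is $E_*+t-2(2-s)\cos2\pi\theta$. If $\varepsilon_0$ is small, smooth dependence on initial data shows that $V_{s,t}$ exists and stays within $\varepsilon$ of this base potential. It also shows that $\partial_sV_{s,t}$ is within $\varepsilon$ of $2\cos2\pi\theta$.

By (10), $\partial_t\ell=0$ and $\partial_s\ell<0$. Therefore $\ell(V_{s,t})\ge\ell(V_*)\ge0$ throughout. By Lemma 6, $V_{s,t}$ is gapped exactly when $h(V_{s,t})>0$.

Define $\tilde h(s,t)=h(V_{s,t})$ if $N(V_{s,t})=\nu$, and $\tilde h(s,t)=0$ otherwise. By (F1), $\tilde h$ is continuous, and it is smooth where it is positive. It vanishes at $t=\pm12$, where $N\in\{0,1\}$. Let
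$$\mathsf h(s)=\max_{|t|\le12}\tilde h(s,t).$$
At $s=0$ the family is the AMO with potential $4\cos2\pi\theta$, at energies covering its spectrum. So $\mathsf h(0)>0$ by Theorem A.

Suppose $0<\mathsf h(s)<h_0$. At a maximizing $t$, (12) gives $\int gw\,d\theta=0$. By Lemma 8, the lower right Dini derivative of $\mathsf h$ is at least $-C\mathsf h(s)$. Thus $e^{Cs}\mathsf h(s)$ is nondecreasing on any interval where $0<\mathsf h<h_0$. The continuous function $\mathsf h$ therefore cannot reach zero, and $\mathsf h(1)>0$.

So some $V_{1,t}$ is gapped with $N(V_{1,t})=\nu$. We have $t\ne0$, because $E_*\in\Sigma$. Since $w\ge\frac12$, the function $V_*+t/2$ lies pointwise between $V_*$ and $V_{1,t}$. Monotonicity of $N$ in the potential gives $N(V_*+t/2)=\nu$.

Hence $N=\nu$ on the interval between $E_*$ and $E_*+t/2$, and the label $\nu$ is open. ∎
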